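# $p$-adic automorphic induction over imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

We lift $p$-adic automorphic forms on $\mathrm{GL}_1$ over a quadratic extension of an imaginary quadratic field to the completed cohomology of arithmetic hyperbolic 3-manifolds. Fix $F=\mathbb Q(\sqrt{-\Delta})\subset\mathbb C$, a quadratic extension $E/F$ with norm $N$ and character $\eta$, an odd prime $p$, and an ideal $\mathfrak f$ of $E$ prime to $p$.

Let $B$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$, and let $D$ be either $B\otimes F$ or $M_2(F)$. In the second case we require every prime of $E$ above $p$ to have even degree over $\mathbb Q_p$. If $p$ does not split in $F$, the two algebras are isomorphic and the requirement is empty. We write

- $S$ for the set of primes of $F$ which divide $pN\mathfrak f$ or ramify in $E$,
- $\mathcal G$ for the ray class group of $E$ modulo $\mathfrak fp^\infty$, and $[w]\in\mathcal G$ for the class of a prime $w$,
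- $\mathbb A$ for the finite adèles of $F$ away from $p$, so that $D\otimes_F\mathbb A\simeq M_2(\mathbb A)$,
- $Y(KU)=D^\times\backslash\big(\mathbb H^3\times \mathrm{GL}_2(\mathbb A)/K\times D_p^\times/U\big)$ for compact open $K$ and $U$, where $D_p=D\otimes\mathbb Q_p$,
- $\tilde H^1(K,O)=\varprojlim_n\varinjlim_U H^1(Y(KU),O/p^n)$ for the integers $O$ of a finite extension of $\mathbb Q_p$,
- $\mathbf T(K)$ for the closure in $\prod_{U,n}\mathrm{End}\,H^1(Y(KU),\mathbb Z/p^n)$ of the $\mathbb Z_p$-algebra generated by the Hecke operators $T_v,S_v^{\pm1}$, $v\notin S$.

For $v\notin S$, of norm $q_v$, set $P_v(X)=\prod_{w|v}(X^{f(w|v)}-[w])$. Call a character $\chi$ of $\mathcal G$ of finite order *admissible* if either $D\simeq B\otimes F$, or $\chi$ is non-trivial on the norm one group of $E_v/F_v$ for both $v\mid p$.

**Theorem.** *There is a compact open $K=\prod K_v\subset\mathrm{GL}_2(\mathbb A)$, with $K_v=\mathrm{GL}_2(\mathcal O_v)$ for $v\notin S$, for which the following hold.*

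1. *There is a continuous $\mathbb Z_p$-algebra homomorphism $\mathbf T(K)\to\mathbb Z_p[[\mathcal G]]$ taking $X^2-T_vX+q_vS_v$ to $P_v(X)$ for all $v\notin S$.*
2. *For admissible $\chi$, the torsion-free module $\tilde H^1(K,\mathbb Z_p[\chi])$ contains a non-zero eigenvector with Hecke polynomials $\chi(P_v)$, $v\notin S$.*

So the representation induced from any continuous character $G_E\to\overline{\mathbb Q}_p^\times$ belongs to a characteristic zero point of a completed Hecke algebra. If $p$ does not split in $F$, every dihedral Artin representation of $G_F$ has an eigenvector in completed Bianchi cohomology.

Calegari and Mazur pose the problem of such a lifting in [CM, §1.1], as one of the simplest instances of $p$-adic functoriality, and single out the case that $E$ is not a CM field. For CM fields $E$ one can interpolate classical CM forms. For the others, all algebraic Hecke characters come from $F$ up to finite order, so classical automorphic induction never gives a cohomological form. Nor is there a Hasse invariant to lead from weight one to weight two. This obstacle is described in the introduction of [AKT], where it is avoided by using residual representations that extend to $G_{\mathbb Q}$. Smith theory [TV] provides quadratic automorphic induction only modulo 2. The Theorem leaves open the case of $\mathrm{GL}_2$ itself when $E$ embeds in $\mathbb Q_p$; see the Remark in §3.

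Our classes come from an abelian fourfold with complex multiplication and a line bundle of index 2. Over $\mathbb C$ only a torus acts, and the resulting periods can be computed. Modulo $p^n$ a whole congruence subgroup of $D^\times$ acts.

Several ingredients are due to others. We remember the passage from indefinite line bundles to group cohomology from work of Kallal and Venkatesh on indefinite theta functions, which we could not consult. It parallels the Eisenstein classes of [KS] and is an algebraic form of the theta classes of [KM]. The use of supersingular reduction to reach $B$ goes back to [Se], and the quaternionic endomorphisms of a CM curve modulo $p^n$ to [Gr]. The theorem of [GK] was applied to periods of automorphic forms in [Ka].

In §1 we reduce part 2 to the existence of suitable classes of degree 2. These are constructed in §2, where the main point is the $p$-adic continuity in Proposition 6. In §3 we find a non-zero period, along a "special geodesic" supplied by Lemma 8, and deduce part 1 from part 2.

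## 1. A criterion for occurrence in completed cohomology

Let $R$ be the $F$-group of pairs $(d,e)\in D^\times\times E^\times$ with $\mathrm{Nrd}\,d=Ne$, and $T$ its central torus of pairs $(1,u)$. Since the different of $F$ is principal, there is a character $\psi$ of $\mathbb A_F/F$ with conductor $\mathcal O_v$ at every finite $v$. Denote upper and lower unipotent matrices by $n(b)$ and $n^-(b)$.

At each place $v\nmid p$, including $\infty$, the group $R(F_v)$ acts on the Schwartz space of $E_v$ by the Weil representation [JL, §1]. We normalise it by

$$\begin{aligned}\omega(n(b),1)\varphi(x)&=\psi(bNx)\varphi(x),\\ \omega(\mathrm{diag}(a,a^{-1}),1)\varphi(x)&=\eta(a)|a|_v\,\varphi(ax),\\ \omega(\mathrm{diag}(Ne,1),e)\varphi(x)&=|Ne|_v\,\varphi(xe).\end{aligned}\tag{1}$$

The Weyl element acts by the Fourier transform times a fourth root of unity.

Identify $\mathbb C$ with an algebraic closure of the fraction field of the Witt vectors of $\overline{\mathbb F}_p$. Let $\mathfrak o$ be the ring of integers of a sufficiently large finite extension of that fraction field, with maximal ideal $\mathfrak m$. Then $R(\mathbb A)$ acts on the module $\mathcal S$ of locally constant, compactly supported functions $E\otimes_F\mathbb A\to\mathfrak o$.

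We fix $\varphi=\bigotimes\varphi_v\in\mathcal S$. For $v\notin S$, $\varphi_v$ is the characteristic function of $\mathcal O_{E,v}$. For $v\in S$, $v\nmid p$, it is that of the units $\equiv1\bmod\mathfrak f$. Choose a compact open product subgroup $K_R\subset R(\mathbb A)$ which fixes $\varphi$, has $e\equiv 1\bmod \mathfrak f$, and equals $R(\mathcal O_v)$ at all $v\notin S$. Let $K$ be its image in $\mathrm{GL}_2(\mathbb A)$, and put $K_T=K_R\cap T(\mathbb A)$.

**Lemma 1.** *Let $v\notin S$ have uniformiser $\varpi$, and set $g_v=\mathrm{diag}(\varpi,1)$.*

*(a) If $v$ splits in $E$ and $e=(\varpi,1)\in E_v$, then*
$$\sum_{g\in K_vg_vK_v/K_v}\omega(g,e)\varphi_v=\varphi_v+\omega(1,e/\bar e)\varphi_v .$$

*(b) If $v$ is inert, no non-zero Schwartz function on $E_v$ is fixed by $g_v^{-1}\mathrm{SL}_2(\mathcal O_v)g_v$.*

In (a), the cosets $n(b)g_vK_v$ together contribute the characteristic function of $(\mathcal O_v\times\mathcal O_v)\cup(\varpi^{-1}\mathcal O_v\times\varpi\mathcal O_v)$. The coset of $\mathrm{diag}(1,\varpi)$ contributes that of the intersection of these two sets.

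In (b), invariance under $n(\varpi^{-1}\mathcal O_v)$ puts the support in $\varpi\mathcal O_{E,v}$. Invariance under $n^-(\varpi\mathcal O_v)$ puts the support of the Fourier transform in $\mathcal O_{E,v}$. So the function is $\mathcal O_{E,v}$-periodic, hence zero. ∎

**Lemma 2.** *Suppose that the groups $H^1(Y(KU),O/p^n)$, for varying $U$ and $n$, contain eigenclasses of unbounded order for one $O$-valued system of Hecke eigenvalues. Then this system has a non-zero eigenvector in $\tilde H^1(K,O)$.*

*Proof.* The module $\tilde H_1=\varprojlim_UH_1(Y(KU),O)$ is finitely generated over the noetherian ring $O[[U_0]]$, for any compact open $U_0$ [CE, §1]. Let $Q$ be its largest quotient on which the Hecke operators have the given eigenvalues. Our eigenclasses are continuous maps $Q\to O/p^n$, so no power of $p$ kills $Q$.

The $p$-power torsion of $Q$ is a finitely generated submodule, hence closed and of bounded exponent. Thus $Q$ has a non-zero compact torsion-free quotient, and therefore a non-zero continuous $O$-linear map to $O$. This is an eigenvector in $\tilde H^1(K,O)=\mathrm{Hom}_{\rm cts}(\tilde H_1,O)$. ∎

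Now let $\chi$ be a character of $\mathcal G$ of finite order, viewed as an idèle class character. Let $U_E\subset(E\otimes\mathbb Q_p)^\times$ be a torsion-free compact open subgroup on which $\chi$ is trivial, and set $\Gamma_T=T(F)\cap U_E$. By the unit theorem, $\Gamma_T\cap K_T$ is infinite cyclic; let $\varepsilon$ generate it.

For a 2-cocycle $\Theta$ and commuting elements $\varepsilon,\gamma$ put $\Theta(\varepsilon\wedge\gamma)=\Theta(\varepsilon,\gamma)-\Theta(\gamma,\varepsilon)$. If $\Theta$ takes values in a module of linear forms, the value of $\Theta(\varepsilon\wedge\gamma)$ on a vector fixed by $\varepsilon$ and $\gamma$ depends only on the class of $\Theta$.

**Proposition 3.** *Let $\mathcal L$ be a free $\mathfrak o$-module of finite rank. Suppose given, for every $n\ge1$, a compact open $U_n\subset D_p^\times$ with $\mathrm{Nrd}\,U_n\subset NU_E$, an action of $\Gamma_n=R(F)\cap(U_n\times U_E)$ on $\mathcal L/p^n$, and a class*
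$$\Theta_n\in H^2\big(\Gamma_n,\mathrm{Hom}(\mathcal S\otimes\mathcal L/p^n,\ \mathfrak o/p^n)\big).$$
*Assume the following.*

*(a) $\Gamma_T$ acts trivially on $\mathcal L/p^n$, and so do all elements of $\Gamma_n$ which are $p$-adically close enough to 1.*

*(b) There are $\ell\in\mathcal L$, $0\ne P\in\mathfrak o$, and $\gamma\in \mathrm{SL}_1(D)\cap K_R$ such that, for every $n$, $\gamma$ lies in $\Gamma_n$, acts trivially on $\mathcal L/p^n$, and satisfies*
$$\sum_{u\in\Gamma_T\backslash T(\mathbb A)/K_T}\chi(u)\,\Theta_n(\varepsilon\wedge\gamma)\big(\omega(1,u)\varphi\otimes\ell\big)\equiv P\mod p^n .\tag{3⋆}$$

*Then the conclusion of part 2 of the Theorem holds for $\chi$.*

*Proof.* Fix $n$ and put $M=\mathrm{Hom}(\mathcal L,\mathfrak o/p^n)$. Let $G^+$ be the image of $R(\mathbb A)$ in $\mathrm{GL}_2(\mathbb A)$, and let $\Gamma^+=\Gamma_n/\Gamma_T\subset D^\times$.

We first integrate over $T$. Since $\chi(e)=1$ for $(d,e)\in\Gamma_n\subset R(\mathbb A)$, the map
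$$\mathrm{Hom}(\mathcal S,M)\to\mathrm{Maps}(R(\mathbb A)/K_R,M),\qquad\Phi\mapsto\big[(g,e)\mapsto\chi(e)\Phi(\omega(g,e)\varphi)\big]$$
is $\Gamma_n$-equivariant. All stabilisers of $\Gamma_T$ on $R(\mathbb A)/K_R$ equal $\varepsilon^{\mathbb Z}$, so the target has no $\Gamma_T$-cohomology above degree 1. The Hochschild–Serre spectral sequence therefore maps its $H^2(\Gamma_n,\cdot)$ to $H^1(\Gamma^+,H^1(\Gamma_T,\cdot))$. A 1-cocycle $a$ of $\Gamma_T$ yields the function $g\mapsto\sum_ua(\varepsilon)(g,eu)$ on $G^+/K$, with $u$ as in (3⋆). In this way $\Theta_n$ produces
$$f(\varphi)\in H^1\big(\Gamma^+,\mathrm{Maps}(G^+/K,M)\big).$$

The construction applies to any compact open subgroup of $R(\mathbb A)$ which meets $T(\mathbb A)$ in $K_T$ and on which $\chi(e)=1$, and to any vector fixed by that subgroup. It commutes with restriction and trace between such levels, and
$$g\cdot f(\varphi)=\chi(e)f(\omega(g,e)\varphi)\qquad\text{for }(g,e)\in R(\mathbb A).\tag{2}$$
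Restricting $f(\varphi)$ to $\gamma^{\mathbb Z}$ and evaluating at $g=1$ and at $\ell$ gives the left side of (3⋆), up to sign. So $p^jf(\varphi)=0$ implies $p^jP\in p^n\mathfrak o$.

Next we trivialise the coefficients. By (a) and weak approximation for $T$, there is a torsion-free open normal $U\subset U_n$ such that $\Gamma'=\Gamma^+\cap U$ acts trivially on $M$. Let $f'$ be the restriction of $f(\varphi)$ to $\Gamma'$.

Fix an inert $v\notin S$, and let $\tau$ be the operator which restricts to $K\cap g_v^{-1}Kg_v$, takes the trace to $g_v^{-1}Kg_v$, and returns to $K$ in the same manner. By Lemma 1(b), $\tau f(\varphi)=0$. The kernel of restriction to $\Gamma'$ is $H^1(\Gamma^+/\Gamma',H^0(\Gamma',\cdot))$. By strong approximation the functions in this $H^0$ factor through the determinant, so $\tau$ acts on the kernel as $(q_v+1)^2$. Consequently
$$p^jf'=0\quad\text{implies}\quad p^j(q_v+1)^2P\in p^n\mathfrak o.\tag{3}$$

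Hasse's norm theorem and weak approximation for $T$ give $\Gamma'=D^\times\cap U\cap G^+$. Hence $\Gamma'\backslash(\mathbb H^3\times G^+/K)$ is a union of components of $Y(KU)$. Extend $f'$ by zero to a class in $H^1(Y(KU),M)$.

If $v\notin S$ splits as $ww'$, then (2) and Lemma 1(a) give $T_vf'=(\chi[w]+\chi[w'])f'$. If $v$ is inert, $T_v$ is the trace to $g_v^{-1}Kg_v$ followed by $g_v$, so $T_vf'=0$ by Lemma 1(b). By (1), the pair $(\varpi,\varpi)$ acts on $\mathcal S$ as $\eta(\varpi)q_v^{-1}$, whence $q_vS_vf'=\chi(\varpi)\eta(\varpi)f'$. Thus $f'$ has Hecke polynomials $\chi(P_v)$.

Finally, $M$ is free over $\mathbb Z_p[\chi]/p^n$, and some coordinate of $f'$ has the same order as $f'$. By (3) this order is unbounded with $n$, and Lemma 2 applies. ∎

## 2. Theta classes from the index theorem of [Mu]

Let $W$ be a non-degenerate skew-hermitian plane over $E$ which is isotropic at all places not above $p$. Taking the trace to $\mathbb Q$ makes it a symplectic space. Its $E$-endomorphisms whose adjoint equals their adjugate form a quaternion algebra $D_0$ over $F$, split exactly where $W$ is isotropic. Define $R_0$ from $D_0$ as $R$ was defined from $D$. A pair $(d,e)$ acts on $W$ by the isometry $de^{-1}$.

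Choose identifications of $W$ with the standard split plane over $\mathbb A$ and at $\infty$. The adelic Heisenberg group of $W$ and the group $R_0(\mathbb A_F)$ then act on a space
$$\mathcal S_\infty\otimes(\mathcal S\otimes_{\mathfrak o}\mathbb C)\otimes\mathcal S_p ,$$
with $R_0$ acting by (1) outside $p$ and smoothly on $\mathcal S_p$. This space carries the theta functional $\theta$, which is invariant under $W$ and $R_0(F)$. Indeed, the Weil representation $\omega_\kappa$ of the unitary group of $W$, attached to an idèle class character $\kappa$ of $E$ extending $\eta$, is compatible with rational points ([GR, §3.1], [HKS, §1]). Our $\omega(d,e)$ is $\kappa(\bar e)^{-1}|Ne|^{1/2}\omega_\kappa(de^{-1})$.

At $\infty$ write $e=(e_1,e_2)\in\mathbb C^2$. A partial Fourier transform turns $\mathcal S_\infty$ into the Schwartz space of row vectors $y\in\mathbb C^2$, with
$$\omega(g,e)\Phi(y)=e_1\bar e_1\,\Phi(e_2^{-1}yg).\tag{4}$$

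By a *CM datum* we mean such a $W$ together with

- an imaginary quadratic field $k\subset D_0$, not central and not split at $p$, with an embedding $k\subset\mathbb C$,
- an $\mathcal O_k\otimes\mathcal O_E$-stable lattice $\Lambda\subset W$ on which the symplectic form has values in $2\mathbb Z$.

Let $C/\mathfrak o$ be an elliptic curve with $C(\mathbb C)=\mathbb C/\mathcal O_k$. Its reduction $\bar C$ is supersingular. Put $A=C\otimes_{\mathcal O_k}\Lambda$, so that $A(\mathbb C)=W_{\mathbb R}/\Lambda$. Half the symplectic form defines a symmetric isogeny $\lambda:A\to A^\vee$. Let $L$ be the pullback of the Poincaré bundle by $(1,\lambda)$; it is rigidified at the origin.

By [Mu, §16], the cohomology of a non-degenerate line bundle on an abelian variety lies in a single degree, and its dimension is the square root of the degree of the associated isogeny. By semicontinuity, the cohomology of $L$ is then $\mathfrak o$-free and commutes with base change.

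Let $\tilde A$ be the inverse limit of $A$ under multiplication by the integers prime to $p$, and put $\mathcal H=H^*(\tilde A,L)$. Prime-to-$p$ quasi-isogenies preserving $\lambda$ act on $(\tilde A,L)$, uniquely if they respect the rigidification. This holds over $\mathfrak o$ and over each of its quotients.

The prime-to-$p$ rational Tate module $W\otimes_F\mathbb A$ acts on $\tilde A$ by translations, and these lift canonically to $L$. Namely, let $\iota$ be the inversion and $t$ any lift of translation by $w/2$; then $t\iota t^{-1}\iota$ lifts translation by $w$ and does not depend on $t$. So the Heisenberg group of $W\otimes_F\mathbb A$ acts smoothly on $\mathcal H$ (compare [MNN]). Its compact open subgroups have order prime to $p$. The Stone–von Neumann theorem therefore holds over $\mathfrak o$ and gives
$$\mathcal H=\mathcal S\otimes\mathcal L,\qquad \mathcal L=\mathrm{Hom}_{\rm Heis}(\mathcal S,\mathcal H),$$
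with $\mathcal L$ free of finite rank, compatibly with base change.

Suppose a quasi-isogeny as above acts on the Tate module through $r\in R_0(\mathbb A)$. It then conjugates the canonical lifts as $\omega(r)$ does. Hence it acts on $\mathcal H$, or on the relevant quotient, as $\omega(r)\otimes\sigma(r)$ for a unique operator $\sigma(r)$.

**Proposition 4.** *The module $\mathcal H$ lies in degree 2, and $\mathcal L\otimes\mathbb C\simeq\mathcal S_p^{\Lambda_p}$. Let $(t,e)\in R_0(F)$, with $t\in Fk$ and $e$ both preserving $\Lambda_p$. Then*
$$\sigma(t,e)=\bar t_1t_2\cdot\omega_p(t,e),$$
*where $t_1,t_2$ are the eigenvalues of $t$ in $M_2(\mathbb C)$, suitably ordered.*

*Proof.* Sending $\Phi$ to the function $h\mapsto\theta(h\Phi)$ on the adelic Heisenberg group identifies $\mathcal S_\infty\otimes\mathcal S\otimes\mathcal S_p^{\Lambda_p}$ with the smooth sections of $L$ on the members of the tower $\tilde A(\mathbb C)$; see [MNN]. Evaluation at the origin becomes $\theta$. As $\omega(t,e)$ preserves $\theta$, it is the geometric action of $(t,e)$.

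Choose $g_0\in\mathrm{SL}_2(\mathbb C)$ such that $t\in Fk$ acts on $z=yg_0$ by $(t_1z_1,t_2z_2)$. The space $W\otimes_{\mathbb Q}\mathbb C$ acts on $\mathcal S_\infty$ through the span of the operators $z_j,\bar z_j,\partial_j,\bar\partial_j$. By (4), the eigenspaces of the complex structure are
$$\mathfrak n=\langle z_1,\bar\partial_1,\bar z_2,\partial_2\rangle$$
and the space obtained from it by exchanging the indices. Order the indices so that $\mathfrak n$ is the antiholomorphic tangent space. The Dolbeault complex is then $\mathcal K\otimes\mathcal S\otimes\mathcal S_p^{\Lambda_p}$, where $\mathcal K=\mathrm{Hom}(\wedge^\bullet\mathfrak n,\mathcal S_\infty)$ is the Koszul complex. The dimension formula quoted from [Mu] shows that $H^*(\mathcal K)$ is a line.

Put $G_j=\exp(-\pi|z_j|^2)$, and define 1-cocycles in one variable each by
$$c_1(z_1)=G_1,\quad c_1(\bar\partial_1)=-\pi G_1,\qquad c_2(\bar z_2)=G_2,\quad c_2(\partial_2)=-\pi G_2 .$$
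The linear form $c\mapsto c(z_1\wedge\bar z_2)(0)$ kills coboundaries and is non-zero on $c_1\otimes c_2$. So $c_1\otimes c_2$ spans $H^*(\mathcal K)=H^2(\mathcal K)$. Computing with this form and (4), we find that $(t,e)$ acts on the line by
$$e_1\bar e_1\cdot(e_2/t_1)\cdot(\bar e_2/\bar t_2)=\bar t_1t_2,$$
because $e_1e_2=t_1t_2$. ∎

**Lemma 5.** *The algebra $\mathrm{End}^0(\bar A)$ contains a quaternion algebra $D'\supset Fk$ over $F$, of Brauer class $[D_0]+[B\otimes F]$, such that $D'\otimes_F\mathbb A=D_0\otimes_F\mathbb A$ on the Tate module.*

Take invertible $j_0\in D_0$ and $j_B\in B=\mathrm{End}^0(\bar C)$ inducing conjugation on $k$. Then $j=j_B\otimes j_0$ is a well-defined quasi-endomorphism of $\bar C\otimes_{\mathcal O_k}\Lambda$. It commutes with $F$, conjugates $k$, and has square $j_B^2j_0^2$. So $D'=Fk\oplus Fkj$ has the stated class. On the prime-to-$p$ Tate module of $\bar C$, the element $j_B$ acts by $x\mapsto\beta\bar x$ for an idèle $\beta$ of $k$. Hence $j$ acts on $W\otimes_F\mathbb A$ as $\beta j_0$, which gives the last assertion. ∎

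From now on we take $D_0=M_2(F)$ if $D\simeq B\otimes F$, and $D_0=B\otimes F$ otherwise. Our requirement on $E$ says that $E$ splits $D_0$, so $D_0$ does come from a plane $W$. We identify $D'$ with $D$, and thus $R(\mathbb A)$ with $R_0(\mathbb A)$. The elements of $R(F)$ are quasi-isogenies of $\bar A$ preserving $\lambda$, as one sees on the Tate module.

Put $A_n=A\otimes\mathfrak o/p^n$. By Drinfeld's rigidity lemma [Kz, 1.1.3], reduction modulo $\mathfrak m$ is injective on homomorphisms of abelian schemes over $\mathfrak o/p^n$, and bijective after inverting $p$. So $\mathfrak D_n=D\cap\mathrm{End}(A_n)$ is an order in $D$, and it contains $\mathcal O_k\otimes\mathcal O_F$ for every $n$.

Shrink $U_E$ so that its elements of norm 1 act trivially on $\mathcal S_p^{\Lambda_p}$, and set
$$U_n=\{d\in(\mathfrak D_n\otimes\mathbb Z_p)^\times:\ \mathrm{Nrd}\,d\in NU_E\}.$$
The group $\Gamma_n$ of Proposition 3 acts on $(\tilde A_n,L)$ and fixes the origin. Restriction to the origin is therefore a morphism
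$$(\mathcal H/p^n)[-2]=R\Gamma(\tilde A_n,L)\longrightarrow\mathfrak o/p^n$$
in the derived category of $(\mathfrak o/p^n)[\Gamma_n]$-modules. Since $\mathcal H/p^n$ is free over $\mathfrak o/p^n$, this is a class
$$\Theta_n\in H^2\big(\Gamma_n,\mathrm{Hom}(\mathcal S\otimes\mathcal L/p^n,\ \mathfrak o/p^n)\big),$$
where $\Gamma_n$ acts on $\mathcal L/p^n$ by $\sigma$.

**Proposition 6.** *This action satisfies condition (a) of Proposition 3.*

*Proof.* For $\Gamma_T$ this is Proposition 4.

Next consider $\Gamma^1=\mathrm{SL}_1(D)\cap U_n$, and let $\mathcal N$ be the kernel of $\sigma$ on it. The quotient $\Gamma^1/\mathcal N$ is a torsion group, because the residue field of $\mathfrak o$ is $\overline{\mathbb F}_p$. We show that $\mathcal N$ is $p$-adically open.

Suppose $D=M_2(F)$, and put $\mathcal O=\mathcal O_F\otimes\mathbb Z_{(p)}$. Then $\mathcal N$ contains $n(m)$ for some integer $m\geq1$. Conjugating by $\mathrm{diag}(1\pm y,(1\pm y)^{-1})$ shows that it contains $n(4my)$ for all small $y\in\mathcal O$. So it contains $n(p^i\mathcal O)$ for large $i$, and likewise $n^-(p^i\mathcal O)$. The identity
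$$n(x)n^-(y)=n^-(y/a)\,\mathrm{diag}(a,a^{-1})\,n(x/a),\qquad a=1+xy,$$
and the triangular decomposition now put the principal congruence subgroup of level $p^{2i}$ in $\mathcal N$.

Suppose $D$ is a division algebra. It is then ramified exactly at the two primes above $p$, so $\Gamma^1$ has finite index in $\mathrm{SL}_1(D)$. The normal core of $\mathcal N$ in $\mathrm{SL}_1(D)$ still has torsion quotient, and so is not central. By Margulis's theorem [Ma], every non-central normal subgroup of $\mathrm{SL}_1(D)$ is open for the topology of the ramified primes.

Now let $(d,e)\in\Gamma_n$ be close to 1, and put $\nu=Ne$. We have
$$(d,e)^2=(d^2/\nu,1)\,(\nu,\nu)\,(1,e/\bar e).$$
The first factor is in $\mathcal N$, and the other two act trivially on $\mathcal L/p^n$ by Proposition 4. So $\sigma(d,e)^2=1$. As $p$ is odd, it remains to show that $\sigma(d,e)$ is unipotent modulo $\mathfrak m$.

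Writing $(d,e)$ as a product of two elements close to 1 if necessary, we may assume $\nu=r+s\sqrt{-\Delta}$ with $r,s\in\mathbb Q$ and $s\ne0$. For $\alpha\in\mathbb Q^\times$ set
$$x=\alpha+\frac{s}{2\alpha}\sqrt{-\Delta},\qquad a=x^2-\nu=\alpha^2-\frac{\Delta s^2}{4\alpha^2}-r\ \in\mathbb Q .$$
By Hensel's lemma, $a$ has a simple zero $\alpha_0\in\mathbb Z_p$ close to 1, as a function of $\alpha$. Choose $\alpha$ small in $\mathbb R$, with $\mathrm{ord}_p(\alpha-\alpha_0)$ large and odd. Then $a<0$, and $\mathrm{ord}_p\,a$ is large and odd. So $k'=\mathbb Q(\sqrt a)$ is imaginary and ramified at $p$.

There is a $p$-adically small $J\in D$ of trace zero with $J^2=a$. If $D=B\otimes F$, take any square root of $a$ in $B$; otherwise take a suitable antidiagonal rational matrix. Then $t=x+J$ is close to 1 and has reduced norm $\nu$. Hence $dt^{-1}\in\mathcal N$ and $\sigma(d,e)=\sigma(t,e)$, and the proof is finished by the following.

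**Claim.** *$\sigma(t,e)$ is unipotent on $\mathcal L/\mathfrak m$.*

We lift $t$ to characteristic zero. Enlarging $\mathfrak o$, let $C'$ be the curve attached to $k'$. Its reduction is supersingular, so $\mathrm{Hom}^0(\bar C',\bar A)$ has rank 4 over $B\supset k'$. The subspace
$$W'=\{h:\ J\circ h=h\circ\sqrt a\}$$
is an $E$-stable $k'$-form of it. For a small $\mathcal O_{k'}\otimes\mathcal O_E$-stable lattice $\Lambda'\subset W'$ put $A'=C'\otimes_{\mathcal O_{k'}}\Lambda'$. Evaluation is a $k'\otimes E$-linear isogeny $\rho:\bar A'\to\bar A$.

Since $J$ has adjoint $-J$, the matrix of $\rho^\vee\lambda\rho$ over $B$ has entries commuting with $k'$, hence lying in $k'$. So $\rho^\vee\lambda\rho$ lifts to $A'$ once $\Lambda'$ is small enough. This makes $(W',k',\Lambda')$ a CM datum, with $W'\otimes_F\mathbb A$ identified with $W\otimes_F\mathbb A$ by $\rho$.

The elements $t$ and $e$ are $\equiv1$ at all primes above $p$. So $(t,e)$ lies in a pro-$p$ group, and $\bar t_1t_2\equiv1\bmod\mathfrak m$. By Proposition 4, $(t,e)$ is unipotent on $\mathcal L'/\mathfrak m$.

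Finally, $\rho^*$ is injective on $H^2$ at every level of the tower. This follows from the descent spectral sequence of the flat cover $\rho$, because $\rho^*L$ has no cohomology below degree 2. Thus $\mathcal L/\mathfrak m$ embeds equivariantly in $\mathcal L'/\mathfrak m$. The Claim and Proposition 6 follow. ∎

## 3. End of the proof: special geodesics

We still have to choose the CM datum so that (3⋆) holds with $P\neq0$. Let $\chi$ be admissible. Put $G(y)=\exp(-\pi|y_1|^2-\pi|y_2|^2)$, and for $\varphi_p\in\mathcal S_p$ define
$$\vartheta(r)=\int_{T(F)\backslash T(\mathbb A_F)}\theta\big(\omega(ru)(G\otimes\varphi\otimes\varphi_p)\big)\chi(u)\,du,\qquad r\in R_0(\mathbb A_F).$$
By (4), the restriction of $\vartheta$ to $\mathrm{SL}_2(\mathbb C)$ is a function on $\mathbb H^3$. It is invariant under the congruence subgroup $\Gamma_0$ of those elements of $\mathrm{SL}_1(D_0)\cap K_R$ which lie in a fixed compact open subgroup fixing $\varphi_p$.

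**Lemma 7.** *For suitable choices of $\varphi_p$ and of the identification of $W\otimes_F\mathbb A$, the function $\vartheta$ on $\mathbb H^3$ is not constant.*

*Proof.* If it is constant, then $\vartheta$ is constant on the adelic points of $\mathrm{SL}_1(D_0)$, by strong approximation. Taking the trace to $g_v^{-1}\mathrm{SL}_2(\mathcal O_v)g_v$ at an inert $v\notin S$, we see from Lemma 1(b) that the constant is 0. So it is enough to make $\vartheta$ non-zero on $\mathbb H^3$.

If $D_0=M_2(F)$, use the model (1) at all places, with $\theta$ the sum over $E$. Let $\varphi_p$ be the characteristic function of a compact open group of units on which $\chi$ is trivial. The $\psi$-Fourier coefficient of $\vartheta$ is the product of the local integrals $\int_{T(F_v)}\varphi_v(u)\chi(u)\,du$, where $\varphi_\infty$ is again a Gaussian. All of these are positive.

If $D_0$ is a division algebra, $\vartheta$ is a twist of the theta lift of $\chi|_T$ from $U(1)$ to the anisotropic group $U(W)$. The splitting over $U(1)$ is the one attached to the trivial character: outside $p$ this is (1), and at $p$ it follows by weak approximation. Rallis's inner product formula [GQT, §11] expresses the square norm of the lift as a non-zero multiple of
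$$L^S(1,\chi/\chi^c)\prod_{v\in S\cup\{\infty\}}\int_{T(F_v)}\langle\omega(u)\varphi_v,\varphi_v\rangle\chi(u)\,du,$$
where $\chi^c\ne\chi$ is the conjugate of $\chi$ over $F$. The $L$-value is non-zero. For $v\nmid p$ the local factor is the square norm of the function $x\mapsto\int\varphi_v(xu)\chi(u)\,du$ on $E_v^\times/T(F_v)$, which does not vanish at $x=1$.

For $v\mid p$ we need $\chi^{-1}$ to occur in the action of the compact group $T(F_v)$. By the conservation relation [SZ], the dimensions in which a character of $U(1)$ first occurs in the two even Witt towers add up to 4. A non-trivial character does not occur in dimension 0, so it occurs for both planes. Thus a suitable $\varphi_p$ gives $\vartheta(r)\ne0$ for some $r$.

The component of $r$ at $p$ can be absorbed into $\varphi_p$, and its component in $R_0(\mathbb A)$ into the identification. Its archimedean component is an element of $\mathrm{SL}_2(\mathbb C)$ times a central element, which only scales $\vartheta$. ∎

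Call a hyperbolic element $\gamma\in\Gamma_0$ *special* if $\mathrm{tr}\,\gamma\in\mathbb Q$ and $-\Delta(\mathrm{tr}^2\gamma-4)$ is not a square in $\mathbb Q_p$. In that case $\sqrt{-\Delta}\,(\gamma-\gamma^{-1})$ generates a non-central imaginary quadratic field $k\subset D_0$ in which $p$ does not split, and $\gamma\in Fk$.

**Lemma 8.** *There are a special $\gamma$ and a parallel unit normal field $\nu$ along its axis such that the integral of $\partial_\nu\vartheta$ over one period is non-zero.*

*Proof.* Write $D_0=H\otimes F$ with $H$ an indefinite quaternion division algebra over $\mathbb Q$. If $D_0$ is split, take $H$ ramified at two primes $\neq p$ that are inert in $F$. Otherwise take it ramified at $p$ and at one inert prime.

The group $\mathrm{SL}_1(H\otimes\mathbb R)$ preserves a plane $\Pi\subset\mathbb H^3$ and its unit normal field $\nu$. Since $\mathrm{SL}_1(D_0)$ is dense in $\mathrm{SL}_2(\mathbb C)$ and $\vartheta$ is not constant, we may conjugate $H$ so that $\partial_\nu\vartheta$ is not identically zero on $\Pi$.

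Let $\Gamma_H\subset H\cap\Gamma_0$ be a torsion-free congruence subgroup. Then $\Gamma_H\backslash\Pi$ is a closed hyperbolic surface. By [GK], a smooth function on such a surface vanishes if its integrals over all closed geodesics do. So the integral $I(\gamma)$ of $\partial_\nu\vartheta$ is non-zero for some $\gamma\in\Gamma_H$.

If $H$ is ramified at $p$, then $-\Delta$ is a square in $\mathbb Q_p$ and $\mathrm{tr}^2\gamma-4$ is not, so $\gamma$ is special.

If $H$ is split at $p$, the closure of $\Gamma_H$ in $\mathrm{SL}_2(\mathbb Q_p)$ is open. The matrix $n(x)n^-(y)$ has $\mathrm{tr}^2-4=xy(4+xy)$, which meets every square class for small $x,y$. Hence $\Gamma_H$ contains a special $\gamma_0$, and $\gamma^m\gamma_0$ is special for all sufficiently divisible $m$. As $\Gamma_H$ is torsion-free, $\gamma_0$ does not carry one fixed point of $\gamma$ to the other. The closed geodesic of $\gamma^m\gamma_0$ therefore follows that of $\gamma$ ever more closely for $m-o(m)$ periods, and its remaining length is $o(m)$. So $I(\gamma^m\gamma_0)=mI(\gamma)+o(m)$, which is non-zero for large $m$. ∎

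Take this $\gamma$ and its field $k$. Choose $\Lambda$ so small that $\varphi_p\in\mathcal S_p^{\Lambda_p}$. Replacing $\gamma$ by a power, we may assume that it has positive eigenvalues, lies in $\mathcal O_k\otimes\mathcal O_F$, and acts trivially on $\mathcal S_p^{\Lambda_p}$. Then $\gamma$ belongs to every $\Gamma_n$, and by Proposition 4 it acts trivially on $\mathcal L$.

The group generated by $\varepsilon$ and $\gamma$ acts on $(\tilde A,L)$ over $\mathfrak o$. So restriction to the origin defines a class $\Theta$ of this group with values in $\mathrm{Hom}(\mathcal H,\mathfrak o)$, which reduces to the restriction of each $\Theta_n$. Define the linear form $P:\mathcal L\to\mathfrak o$ by
$$P(\ell)=\sum_{u\in\Gamma_T\backslash T(\mathbb A)/K_T}\chi(u)\,\Theta(\varepsilon\wedge\gamma)\big(\omega(1,u)\varphi\otimes\ell\big).$$

**Proposition 9.** *For at least one of the two embeddings $k\subset\mathbb C$, the form $P$ is non-zero.*

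*Proof.* We extend scalars to $\mathbb C$ and use the Dolbeault complex from the proof of Proposition 4. Let $c=c_1\otimes c_2$, and let $\Phi\in\mathcal S\otimes\mathcal S_p^{\Lambda_p}$ be fixed by $\varepsilon$ and $\gamma$. Suppose that $b_1,b_2\in\mathcal K^1$ and $a\in\mathcal K^0$ satisfy
$$db_1=(\varepsilon-1)c,\qquad db_2=(\gamma-1)c,\qquad da=(\gamma-1)b_1-(\varepsilon-1)b_2 .\tag{5}$$
By the definition of $\Theta$, we then have $\Theta(\varepsilon\wedge\gamma)([c]\otimes\Phi)=\pm\theta(a\otimes\Phi)$.

Let $X_j$ be the generator of the action on $\mathcal K$ of the unitary dilations $\phi(z_j)\mapsto r\phi(rz_j)$, $r>0$. Such a dilation takes $c_1$ to the cocycle with values $G_1(rz_1)$ and $-\pi r^2G_1(rz_1)$, and similarly for $c_2$. Differentiating at $r=1$ gives
$$X_jc_j=dh_j,\qquad h_1=-2\pi\bar z_1G_1,\quad h_2=-2\pi z_2G_2 .$$
Put $Y_1=X_1+X_2$, $Y_2=X_1-X_2$, and
$$\beta_1=h_1\otimes c_2-c_1\otimes h_2,\qquad\beta_2=h_1\otimes c_2+c_1\otimes h_2 .$$
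Then $d\beta_j=Y_jc$ and $Y_2\beta_1-Y_1\beta_2=-2\,d(h_1h_2)$.

By (4), $\gamma$ acts on $\mathcal K$ as $\exp(s_2Y_2)$. The unit $\varepsilon$ acts as $\exp(s_1Y_1)$ composed with a rotation $z\mapsto\zeta z$, $|\zeta|=1$. Both $s_j$ are non-zero real numbers. The rotations fix $c$, $\beta_1$, $\beta_2$ and $h_1h_2$. Hence (5) is solved by
$$b_j=\int_0^{s_j}\exp(xY_j)\beta_j\,dx,\qquad a=-2\int_0^{s_1}\!\!\int_0^{s_2}\exp(x_1Y_1+x_2Y_2)(h_1h_2)\,dx_2\,dx_1 .$$

Take $\ell=[c]\otimes\varphi_p$. By weak approximation, the sum over $u$ and the integral over $x_1$ combine to a non-zero multiple of the integral over $T(F)\backslash T(\mathbb A_F)$. Moreover,
$$h_1h_2=4\pi^2\,\omega(g_0)(\bar y_1y_2G),\qquad \frac{\partial}{\partial\bar b}\,\omega(n(b))G\,\Big|_{b=0}=-\pi\bar y_1y_2G .$$
So $P(\ell)$ is a non-zero multiple of
$$\int_0^{s_2}\frac{\partial}{\partial\bar b}\,\vartheta\big(g_0\,\mathrm{diag}(e^x,e^{-x})\,n(b)\big)\Big|_{b=0}\,dx .$$

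As $x$ varies, the point at $b=0$ runs through one period of the axis of $\gamma$. The real and imaginary parts of $b$ give a parallel orthonormal frame normal to the axis. Complete $\nu$ to such a frame $(\nu,\nu')$. Up to a non-zero factor, the last integral is
$$\int_\gamma\partial_\nu\vartheta\ \pm\ i\int_\gamma\partial_{\nu'}\vartheta .$$
Changing the embedding of $k$ exchanges $z_1$ and $z_2$. This replaces $\partial/\partial\bar b$ by $\partial/\partial b$, and so reverses the sign. By Lemma 8, the two expressions cannot both vanish. ∎

We can now prove the Theorem. Choose the embedding as in Proposition 9, and $\ell\in\mathcal L$ with $P(\ell)\neq0$. Condition (b) of Proposition 3 then holds with $P=P(\ell)$, and condition (a) is Proposition 6. This proves part 2.

An eigenvector as in part 2 defines a continuous homomorphism $\mathbf T(K)\to\mathbb Z_p[\chi]$. Since $K$ does not depend on $\chi$, these combine to a continuous map
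$$\mathbf T(K)\to\prod_{\chi\ \rm admissible}\mathbb Z_p[\chi].$$

The natural map from $\mathbb Z_p[[\mathcal G]]$ to this product is injective. This is clear if every character of finite order is admissible. Otherwise let $v,v'$ be the primes of $F$ above $p$. The units of $E$ have rank 1, so the kernel of the projection of their $p$-adic closure to $E_{v'}^\times$ is finite. Hence the image of $T(F_v)$ in $\mathcal G$ contains an element $g$ of infinite order, and likewise that of $T(F_{v'})$ contains such a $g'$. If all admissible characters kill $\mu\in\mathbb Z_p[[\mathcal G]]$, then all characters of finite order kill $\mu(g-1)(g'-1)$. Neither $g-1$ nor $g'-1$ is a zero divisor, so $\mu=0$.

Being compact, $\mathbb Z_p[[\mathcal G]]$ is thus a closed subring of the product. It contains the images of all $T_v$ and $S_v^{\pm1}$, which are read off from the $P_v$. It therefore contains the image of $\mathbf T(K)$, and this is part 1. ∎

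**Remark.** If $E$ embeds in $\mathbb Q_p$, the Theorem gives the lifting only to the inner form $(B\otimes F)^\times$. In particular it does not produce the nearly ordinary families on $\mathrm{GL}_2$ in terms of which [CM] is written. The restriction comes from Lemma 5: since $E$ splits $D_0$, the algebras $D'$ and $B\otimes F$ become isomorphic over $E$. Removing it would require a $p$-adic Jacquet–Langlands transfer at the primes above $p$, which we do not prove.
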